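# Singularity subsets and images of pseudoholomorphic maps in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hironaka's principalization theorem for $\bar\partial$-stable ideals on compact smooth almost complex manifolds. It follows that every degeneracy locus of a pseudoholomorphic map with compact domain is a pseudoholomorphic subvariety. This answers a question of W. Zhang, who treated domains of real dimension four. We also deduce a stratified form of Remmert's proper mapping theorem in all dimensions.

## 1. Introduction

Manifolds have no boundary, and all data are $C^\infty$. Dimensions and ranks are complex unless stated otherwise. Volumes and Hausdorff measures $\mathcal H^s$ refer to Hermitian metrics.

Following Zhang [Z3], an *irreducible subvariety* of dimension $k$ is the image of a somewhere immersed pseudoholomorphic map from a compact connected almost complex manifold of dimension $k$. A *subvariety* is a finite union of these. We ignore multiplicities.

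### Previous results

Let $f:X\to M$ be pseudoholomorphic, with $X$ compact and connected of dimension $n$. Zhang [Z3, §3] asks whether the singularity subset and the image of $f$ are always subvarieties. The best results I know of are the following.

* The singularity subset is a subvariety when $n=2$ ([Z1, Theorem 5.5], [Z3, Theorems 1.3 and 4.6]). For $n>2$ and $f$ somewhere immersed, it is known to be an intersection of sets with finite $\mathcal H^{2n-2}$-measure and a positive cohomology assignment [Z3, Proposition 4.5]. Whether such sets are subvarieties is asked in [Z2, §2] and, in connection with sections of the canonical bundle, in [BZ, §4].
* The image is a subvariety when $\dim X=2$ or $\dim M=2$ [Z3, Theorems 1.1 and 1.2]. It is an analytic set when $M$ is a complex manifold [CZ].

### New results

Let $r$ be the maximal rank of $df$. We assume no integrability, analyticity or taming condition, and the dimensions are arbitrary.

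**Theorem 1 (singularity subsets).** *For every $k<r$, the set $\Sigma_k=\{x:\operatorname{rank}df_x\le k\}$ is a finite union of irreducible subvarieties of dimension at most $n-1$. It is also a finite disjoint union of locally closed almost complex submanifolds of finite volume.*

*The same holds for the zero set of a section $s\not\equiv0$ with $\bar\partial s=0$ of any complex vector bundle on $X$ with a $\bar\partial$-operator. For line bundles, and for $\Sigma_{n-1}$ when $r=n=\dim M$, all the subvarieties can be taken of dimension $n-1$.*

**Theorem 2 (images).** *Suppose $r\ge1$.*

*(a) There are compact sets $f(X)=A_r\supset\dots\supset A_0\supset A_{-1}=\emptyset$ with $\mathcal H^{2j}(A_j)<\infty$, such that $A_j\setminus A_{j-1}$ is the image of a proper pseudoholomorphic immersion $Y_j\to M\setminus A_{j-1}$. Here $Y_j$ is a possibly empty almost complex manifold of dimension $j$, with finite volume and finitely many components.*

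*(b) There is a compact set $B\subset f(X)$ of $\sigma$-finite $\mathcal H^{2r-2}$-measure such that $f(X)\setminus B$ is a connected embedded almost complex submanifold of dimension $r$, dense in $f(X)$. Integration over it is a closed current on $M$.*

*(c) If $r=1$, $r=\dim X$ or $r=\dim M$, then $f(X)$ is an irreducible subvariety.*

Part (c) contains both image theorems of [Z3]. For $2\le r<\min(\dim X,\dim M)$ I do not construct a compact smooth $r$-dimensional parametrization of $f(X)$. In that range the image question is answered only in the form (a), (b). Part (a) is Elkhadhra's notion of a $J$-analytic set [E], with immersed strata in place of embedded ones. For $r=n$, the bound on $B$ also follows from the regularity theory of semicalibrated currents [S, MPSS], which we do not use.

Both theorems rest on a resolution theorem. Let $\mathcal A$ be the sheaf of smooth complex-valued functions. An *ideal* is a locally finitely generated ideal sheaf, and $Z(I)$ is its zero set. A *$J$-ideal* is an ideal preserved by all vector fields of type $(0,1)$. Equivalently, its local generators satisfy $\bar\partial g_a=\sum_b g_bA_{ab}$ with smooth $(0,1)$-forms $A_{ab}$.

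**Theorem 3 (principalization).** *Let $I\neq0$ be a $J$-ideal on a compact connected almost complex manifold $X$. There is a sequence*
$$X_l\to\dots\to X_1\to X_0=X$$
*of pseudoholomorphic maps of compact smooth almost complex manifolds, each a blow-up along an almost complex submanifold lying over $Z(I)$, such that the pull-back of $I$ to $X_l$ is locally generated by a monomial in smooth complex-valued coordinates. Each coordinate occurring in the monomial generates a $J$-ideal.*

### Method

We follow Hironaka's induction [H], as simplified by Giraud, Villamayor, Bierstone–Milman [BM], Włodarczyk [W] and Kollár [K]. Homogenization and the use of germs along compact sets come from [W]. The ideals $W_s$, the treatment of the boundary and of monomials, and gluing by disjoint unions come from [K].

There are two new difficulties. First, $J$ need not lift to a blow-up, even at a point (compare [HST]). We show that it lifts when the centre is defined by a $J$-ideal. Second, there need be no almost complex hypersurface of maximal contact. We therefore change $J$ at each step of the induction, by a tensor whose coefficients lie in the ideal of every admissible centre. The algorithm is defined without reference to $J$, and we prove that its centres are $J$-ideals for every compatible $J$.

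## 2. $J$-ideals and blow-ups

Vector fields are complex unless called real. A *chart at $p$* is a smooth chart $z=(z_1,\dots,z_n)$ into $\mathbb C^n$ centred at $p$. When $J$ is given, we take $dz_p$ complex linear. Sums, products and pseudoholomorphic pull-backs of $J$-ideals are $J$-ideals.

**Lemma 2.1.** *Let $U$ be a connected almost complex manifold of dimension $n$, and let $g=(g_1,\dots,g_k)\not\equiv0$. Suppose $\bar Lg_a\in(g,\bar g)$ for all $a$ and all $(0,1)$-fields $\bar L$. Then $g$ has finite order at every point, and its initial form there is a holomorphic polynomial on the tangent space. The zero set of $g$ has $\sigma$-finite $\mathcal H^{2n-2}$-measure.*

*Proof* (compare [Bä]). For a local frame $L_j$ of $T^{1,0}$, the operator $\Delta=\sum L_j\bar L_j$ has real elliptic principal part, and $|\Delta g|\le C(|g|+|dg|)$ locally. By Aronszajn's theorem [A], a vector-valued solution of such an inequality that vanishes to infinite order at a point vanishes identically.

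If $g$ has order $e$ at $x$, then $\bar Lg$ has order at least $e$. So the initial form is holomorphic, and the $e$-th derivative of $g$ at $x$ is complex multilinear. Fix real coordinates and suppose $e\geq1$. Then some $\partial^\alpha g_a$ with $|\alpha|=e-1$ vanishes at $x$ and has nonzero complex linear differential there. Hence the zero set lies in countably many submanifolds of real codimension two. ∎

The lemma applies to generators of a $J$-ideal. It also applies to preimages of an almost complex submanifold $\Lambda$ under a pseudoholomorphic map $f$. Write $\Lambda=\{w=0\}$ locally, with $w$ a submersion whose differential is complex linear along $\Lambda$. The coefficients of $\bar\partial w$ lie in $(w,\bar w)$, so $g=w\circ f$ satisfies the differential hypothesis.

**Lemma 2.2.** *In a chart $(v,w,y)$, let $C=\{v=w=0\}$. Then $g\in(v)+(w)^d$ if and only if*
$$\partial_w^\alpha\partial_{\bar v}^\beta\partial_{\bar w}^\gamma g|_C=0\qquad\text{for all }|\alpha|<d\text{ and all }\beta,\gamma .$$

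*Proof.* Necessity is clear. Let $m_i$ be the monomial generators of the ideal. The condition says that the Taylor series of $g$ along $C$ is a combination of the $m_i$. By Borel's lemma with parameters, $g=\sum a_im_i+\varphi$ with $\varphi$ flat along $C$. Finally $\varphi=\sum_i m_i\big(\bar m_i\varphi/\sum_j|m_j|^2\big)$, and these coefficients are smooth. ∎

The case with no $w$ shows that each remaining coordinate is a non-zero-divisor in $\mathcal A/(v)$.

A *centre* is an ideal $\mathcal C$ generated, near each of its zeros, by the components of a submersion $w$ into some $\mathbb C^k$. These are the "holomorphic ideals" of [BCL]. The *blow-up* $\pi:X'\to X$ of $\mathcal C$ is given locally by
$$\{(x,[\xi])\in U\times\mathbb{CP}^{k-1}:w(x)\in\mathbb C\xi\},$$
and is empty if $k=0$. Two systems of $k$ generators differ by a matrix that is invertible near $Z(\mathcal C)$. So the blow-up depends only on $\mathcal C$ and is natural under local diffeomorphisms. We write $\sigma$ for a local generator of $\pi^*\mathcal C$.

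A *$J$-centre* is a centre that is a $J$-ideal. In that case $dw$ is complex linear along $Z(\mathcal C)$, so $Z(\mathcal C)$ is an almost complex submanifold.

**Lemma 2.3.** *Let $\pi$ be the blow-up of a $J$-centre.*

1. *There is a unique smooth almost complex structure on $X'$ making $\pi$ pseudoholomorphic.*
2. *If $\alpha$ is a $(1,0)$-form on $X'$, then $\sigma\alpha$ is locally a smooth combination of pull-backs of $(1,0)$-forms.*
3. *If $V$ is a $(1,0)$-field on $X$, then $V'=\sigma V$ extends smoothly from $\{\sigma\ne0\}$ to a $(1,0)$-field, and $V'\sigma\in(\sigma)$.*

*Proof.* Take a chart at $p\in Z(\mathcal C)$ with $\mathcal C=(z_1,\dots,z_k)$. For $j\le k$ we have $\partial z_j=dz_j-\sum_{l\le k}z_lA_{jl}$. Use the blow-up chart $z_l=\sigma\xi_l$ for $l\le k$, with $\xi_1=1$. Put $\theta_j=\pi^*\partial z_j$ for $j=1$ and for $j>k$. For $2\le j\le k$ put
$$\theta_j=\frac{\pi^*\partial z_j-\xi_j\pi^*\partial z_1}{\sigma}=d\xi_j-\sum_{l\le k}\xi_l\,(\pi^*A_{jl}-\xi_j\pi^*A_{1l}).$$
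These forms are smooth.

At a point over $p$ we have $\theta_1=d\sigma$, and $\theta_j=dz_j$ for $j>k$. At such a point every pulled-back form lies in the span of these forms and their conjugates. Hence all the $\theta_j,\bar\theta_j$ are independent there. The $\theta_j$ are therefore a $(1,0)$-coframe for an almost complex structure nearby. It agrees with $J$ on the dense set $\{\sigma\neq0\}$, which gives uniqueness and gluing.

Statement 2 is clear from the coframe. Statement 3 holds because each $\theta_j(\sigma V)$ is smooth and $V'\sigma=\sigma\,\pi^*(Vz_1)$. ∎

## 3. Marked ideals

A *marked ideal* $\mathbf I=(X,\mathcal N,E,I,d)$ of dimension $m$ consists of:

* a smooth manifold $X$ and a centre $\mathcal N$ whose zero set $N$ has real dimension $2m$;
* a finite ordered list $E$ of centres;
* an ideal $I$ of $\mathcal O=\mathcal A/\mathcal N$, and an integer $d\ge1$.

A tilde denotes the preimage in $\mathcal A$ of an ideal of $\mathcal O$. We impose two conditions.

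1. Each $p\in N$ has an *adapted chart*: $\mathcal N=(z_1,\dots,z_c)$, and the members of $E$ vanishing at $p$ are ideals $(z_j)$ with distinct $j>c$.
2. There exists a *compatible* almost complex structure $J$, meaning that $\mathcal N$, $\tilde I$ and the members of $E$ are $J$-ideals.

The structure $J$ is not part of the data. Coordinates generating $J$-ideals have complex linear differential at $p$. So adapted charts can be chosen with $dz_p$ complex linear for any given compatible $J$.

Let $\operatorname{ord}_pI$ be the least vanishing order at $p$ of the functions $g|_N$, for $g\in I$. The *support* is the closed set $S(\mathbf I)=\{p\in N:\operatorname{ord}_pI\ge d\}$.

### Derivatives

For a sublist $F\subset E$, let $\mathcal D_F$ be the sheaf of vector fields preserving $\mathcal N$ and each member of $F$. It is closed under brackets and acts on $\mathcal O$. Put $D_FI=I+\mathcal D_FI$ and $D=D_\emptyset$. These definitions do not involve $J$.

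For compatible $J$ we have $T^{0,1}\subset\mathcal D_F$, so $\mathcal D_F$ is closed under taking $(1,0)$-parts. Near the origin of an adapted chart, the $\partial_{z_j}$ span a complement of $T^{0,1}$. Thus $\mathcal D_F$ is generated by $T^{0,1}$, by $\mathcal N\partial_{z_j}$ for $j\le c$, by $z_j\partial_{z_j}$ for $(z_j)\in F$, and by the remaining $\partial_{z_j}$. In particular $D_FI$ is locally finitely generated. It is a $J$-ideal because
$$\bar L(\xi g)=\xi(\bar Lg)+[\bar L,\xi]g .$$
Moreover $DI=I+\sum_{j>c}\mathcal O\,\partial_{z_j}I$, and $DI$ also contains all $\partial_{\bar z_j}I$. Consequently
$$\operatorname{ord}_pD_FI\ge\operatorname{ord}_pI-1,\qquad S(\mathbf I)=Z(D^{d-1}I).\tag{1}$$

**Lemma 3.1.** *Let $\mathcal C$ be a $J$-centre with zero set $C$.*

*(a) Every $J$-ideal of $\mathcal A$ vanishing on $C$ is contained in $\mathcal C$.*

*(b) Suppose $J$ is compatible with $\mathbf I$, that $\mathcal N=(v)$ and $\mathcal C=(v,w)$ in a chart $(v,w,y)$, and that $C\subset S(\mathbf I)$. Then $I\subset\mathcal C^d\mathcal O$.*

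*Proof.* (a) Write $\mathcal C=(w)$, and choose $(0,1)$-fields with $\bar L_j\bar w_l=\delta_{jl}$. Let $g$ lie in the given ideal. We claim that $g\in(w)+(\bar w)^s$ for all $s$. For $s=1$ this is Hadamard's lemma. Suppose $g\equiv\sum_{|\beta|=s}a_\beta\bar w^\beta$ modulo $(w)$. The $\bar L_j$ preserve both $(w)$ and the given ideal, so
$$0=\bar L^\beta g|_C=\beta!\,a_\beta|_C .$$
Thus $a_\beta\in(w,\bar w)$, which proves the claim. Lemma 2.2 now gives $g\in(w)$.

(b) For $g\in\tilde I$ and $|\alpha|<d$, part (a) and (1) give $\partial_w^\alpha g\in\mathcal C$. Apply Lemma 2.2. ∎

### Transforms

Let $J$ be compatible. A $J$-centre $\mathcal C$ is *$J$-admissible* if $Z(\mathcal C)\subset S(\mathbf I)$ and, near each of its zeros, $\mathcal C$ is generated by $z_1,\dots,z_c$ and possibly further coordinates of an adapted chart. The *transform* $\mathbf I'$ under its blow-up has the same $d$, and
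$$\mathcal N'=\sigma^{-1}\pi^*\mathcal N,\qquad I'=\sigma^{-d}\pi^*I\subset\mathcal O'.$$
The list $E'$ consists of the strict transforms of the members of $E$, followed by $(\sigma)$. The strict transform of $\mathcal E$ is $\sigma^{-1}\pi^*\mathcal E$ over the components of the centre along which $\mathcal E\subset\mathcal C$, and is $\pi^*\mathcal E$ elsewhere.

The division defining $I'$ is possible by Lemma 3.1, and is unique because $\sigma$ is a non-zero-divisor in $\mathcal O'$. The standard blow-up charts provide adapted charts. Since $\bar L\sigma\in(\sigma)$, dividing a $J$-ideal by $\sigma$ gives a $J$-ideal. Hence the lift of $J$ is compatible with $\mathbf I'$. The transform itself does not depend on $J$, and $\pi(S(\mathbf I'))\subset S(\mathbf I)$.

In a sequence of such blow-ups, a subscript $i$ denotes the $i$-th stage. We write $(G,s)_i$ for the transform of an ideal $G$ with mark $s$. Mark $0$ means plain pull-back.

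Let $V\in\mathcal D_F$ have type $(1,0)$. Then $V'=\sigma V$ preserves $(\sigma)$ and the pull-backs of $\mathcal N$ and of the members of $F$. So $V'\in\mathcal D_{F'}$, where $F'$ consists of the strict transforms of $F$ and $(\sigma)$. If $\pi^*g=\sigma^sg'$, then
$$V'g'=\sigma^{1-s}\pi^*(Vg)-s\lambda g',\qquad\lambda=V'\sigma/\sigma\in\mathcal A.\tag{2}$$

**Lemma 3.2 (Giraud's lemma).** *For $0\le j\le d$, a $J$-admissible sequence for $\mathbf I$ is $J$-admissible for $(D_F^jI,d-j)$, and*
$$(D_F^jI,d-j)_i\subset D_{F_i}^jI_i .$$

*Proof.* For one blow-up, admissibility follows from (1). The ideal $D_FI$ is generated by $I$ and its derivatives along the $(1,0)$-fields in $\mathcal D_F$. So (2) with $s=d$ gives the inclusion for $j=1$. Induct on $j$, and then on the number of blow-ups. ∎

## 4. Reduction to a hypersurface

From now on we work with germs along a compact set $K\subset X$ and along its preimages $K_i$.

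Fix $F\subset E$, and put $b=d!$ and $W_0=\mathcal O$. For $s\geq1$, let $W_s$ be the sum of all products
$$\prod_a D_F^{d-s_a}I\qquad\text{with }1\le s_a\le d,\quad\sum_a s_a\ge s.$$
Products with at most $s$ factors suffice. These are $J$-ideals for every compatible $J$, and
$$I\subset W_d,\qquad W_sW_t\subset W_{s+t},\qquad D_FW_s\subset W_{s-1},\qquad T:=W_1=D_F^{d-1}I.$$
In particular,
$$\text{the fields in }T^{0,1}+\tilde T\,\mathcal D_F\text{ preserve every }W_s.\tag{3}$$

We consider two situations.

**(B)** $F=E\setminus\{\mathcal E\}$ for some $\mathcal E\in E$, and $u$ is a local generator of $\mathcal E$.

**(C)** $F=E$, $K\subset S(\mathbf I)$, and $u$ is a *contact function*. This means that $u$ is a section of $\tilde T$ near $K$, and that for each $p\in K$ some $\xi\in\mathcal D_E$ has $\xi u(p)\ne0$.

In (C) we have $\bar Lu\in\tilde T$, so $du_p$ is complex linear. It is independent of the differentials of the coordinates defining $\mathcal N$ and $E$, since these annihilate $\xi(p)$. So $u$ is a further coordinate of an adapted chart.

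In both cases put $\mathcal Q=\mathcal N+(u)$ and $Q=Z(\mathcal Q)$, and define
$$\mathbf I_u=(X,\ \mathcal Q,\ F,\ W_b\cdot(\mathcal A/\mathcal Q),\ b).$$
This has dimension $m-1$.

**Lemma 4.1.** *Let $K\subset S(\mathbf I)\cap Q$, and let $J$ be compatible with $\mathbf I$. There is a structure $J^*$ near $K$, compatible with $\mathbf I_u$, such that every $J^*$-admissible sequence for $\mathbf I_u$ is $J$-admissible for $\mathbf I$. Along any such sequence,*
$$S((\mathbf I_u)_i)=S(\mathbf I_i)\cap Q_i.\tag{4}$$
*In case (C), moreover, $S(\mathbf I_i)\subset Q_i$.*

*Proof.* Normalizing the $(1,0)$-part of $\partial_u$ gives a local field $V\in\mathcal D_F$, of type $(1,0)$ for $J$, with $Vu=1$.

In case (B), take $J^*=J$. In case (C), define $V$ near all of $K$ by a partition of unity, and set
$$T^{0,1}_{J^*}=\{\bar L-(\bar Lu)V:\ \bar L\in T^{0,1}_J\}.$$
Since $\bar Lu\in\tilde T$, this bundle equals $T^{0,1}_J$ on $K$. So it defines an almost complex structure near $K$. Its sections annihilate $u$, lie in $\mathcal D_E$, and preserve each $W_s$ by (3). Hence $J^*$ is compatible with $\mathbf I_u$.

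Suppose the first $i$ blow-ups of the sequence are $J$-admissible for $\mathbf I$. We prove the assertions about supports at stage $i$, and then show that the next centre is $J$-admissible.

*Supports.* By Lemma 3.2 and (1), the transforms $W_{s,i}=(W_s,s)_i$ are defined and have order at least $s$ on $S(\mathbf I_i)$. The ideal of $(\mathbf I_u)_i$ is the image of $W_{b,i}$. This gives the inclusion $\supset$ in (4).

Define locally $u_{j+1}=\pi^*u_j/\sigma$ and $V_{j+1}=\sigma V_j$, starting from $u$ and $V$. Then $\mathcal Q_i=\mathcal N_i+(u_i)$. In case (C) we have $u_i\in\tilde W_{1,i}$, so $S(\mathbf I_i)\subset Q_i$. By (2) and induction,
$$V_iu_i\ne0\text{ on }Q_i,\qquad V_iW_{s,i}\subset W_{s-1,i}+W_{s,i}.$$

Let $x\in S((\mathbf I_u)_i)$. For $1\le s\le d$, the inclusion $W_{s,i}^{b/s}\subset W_{b,i}$ shows that $W_{s,i}|_{Q_i}$ has order at least $s$ at $x$. As $I_i\subset W_{d,i}$, we get
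$$\operatorname{ord}_x\big((V_i^jg)|_{Q_i}\big)\ge d-j\qquad(g\in I_i,\ 0\le j<d).\tag{5}$$

The function $u_i$ belongs to a $J_i$-ideal vanishing at $x$, namely $\mathcal Q_i$ in case (B) and $\tilde W_{1,i}$ in case (C). So $t=(du_i)_x$ is complex linear. Choose complex linear coordinates $(t,y)$ on $T_xN_i$ such that $V_i(x)$ is a multiple of $\partial_t$.

Suppose $e=\operatorname{ord}_xI_i<d$. By Lemma 2.1 on $N_i$, some $g\in I_i$ has a nonzero holomorphic initial form $\sum_jt^jP_j(y)$ of degree $e$. If $P_j\ne0$, then $(V_i^jg)|_{Q_i}$ has order $e-j$. This contradicts (5), and proves (4).

*The next centre.* Let $\mathcal C$ be $J_i^*$-admissible for $(\mathbf I_u)_i$. By (4), $Z(\mathcal C)\subset S(\mathbf I_i)$. In a chart adapted to $(\mathbf I_u)_i$ and $\mathcal C$, replace the generators of $\mathcal Q_i$ by generators of $\mathcal N_i$ together with $u_i$. This gives a chart adapted to $\mathbf I_i$ and $\mathcal C$. Case (B) is now complete.

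In case (C) we must still show that $\mathcal C$ is a $J_i$-ideal. Write $\tilde T_i=\tilde W_{1,i}$. We carry two further statements through the induction.

(i) $\tilde T_i$ is a $J_i^*$-ideal.

(ii) $\alpha(\bar L)\in\tilde T_i$ for every $(1,0)$-form $\alpha$ of $J_i^*$ and every $(0,1)$-field $\bar L$ of $J_i$.

Both hold for $i=0$ by construction. By (i) and Lemma 3.1(a), $\tilde T_i\subset\mathcal C$. By (ii), a $(0,1)$-field of $J_i$ differs from a $(0,1)$-field of $J_i^*$ by a field with coefficients in $\mathcal C$. It therefore preserves $\mathcal C$, as required.

Both structures now lift to the same blow-up, and $\pi^*\tilde T_i=\sigma\tilde T_{i+1}$. This gives (i) at the next stage. For $\alpha$ and $\bar L$ at that stage, Lemma 2.3(2) for $J_i^*$ writes $\sigma\alpha$ as a combination of pulled-back $(1,0)$-forms of $J_i^*$. Also $d\pi(\bar L)$ has type $(0,1)$ for $J_i$. Hence $\sigma\alpha(\bar L)\in\pi^*\tilde T_i$, which gives (ii). ∎

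The next lemma replaces Włodarczyk's gluing automorphism by a Moser flow.

**Lemma 4.2.** *Let $u_0,u_1$ be contact functions at $p\in S(\mathbf I)$, and let $J$ be compatible. There is a local diffeomorphism $\phi$ near $p$, fixing $S(\mathbf I)$ pointwise, with $\phi^*\mathbf I_{u_1}=\mathbf I_{u_0}$. Every $J$-admissible sequence for $\mathbf I$, given along a compact subset of $S(\mathbf I)$ in the domain of $\phi$, is its own pull-back by $\phi$.*

*Proof.* Choose $V\in\mathcal D_E$ of type $(1,0)$ with $Vu_0(p)$ and $Vu_1(p)$ both nonzero. Rescale $u_0,u_1$ by constants so that both values are $1$. Put $u_t=(1-t)u_0+tu_1$ for $t\in[0,1]$.

At $p$ we have $Vu_t=1$ and $\bar Vu_t=0$. So the real linear equation
$$a_t\,Vu_t+\bar a_t\,\bar Vu_t=u_0-u_1$$
has a unique smooth solution $a_t$ near $p$. Since $u_0-u_1$ and $\bar Vu_t$ lie in $\tilde T$, the equation shows that $a_t\in\tilde T$, with coefficients smooth in $t$.

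The real field $\xi_t=a_tV+\bar a_t\bar V$ vanishes on $S(\mathbf I)$. Its flow $\phi_t$ therefore exists near $p$ for $t\in[0,1]$, and satisfies $u_t\circ\phi_t=u_0$. If a real field preserves an ideal, then so does its flow, because the pulled-back generators satisfy a linear ODE. By (3), $\phi=\phi_1$ preserves $\mathcal N$, $E$ and $W_b$. Hence $\phi^*\mathbf I_{u_1}=\mathbf I_{u_0}$.

Now take a $J$-admissible sequence with centres $\mathcal C_i$. Lemmas 3.1 and 3.2 give $\tilde T_i\subset\mathcal C_i$. Writing $aV=(a/\sigma)(\sigma V)$ at each step, we see that $\xi_t$ lifts to $X_i$, locally as
$$a_{t,i}V_i+\bar a_{t,i}\bar V_i,\qquad a_{t,i}\in\tilde T_i,\quad V_i\text{ of type }(1,0).$$
This field preserves $\mathcal C_i$. Inductively, the flow lifts to every $X_i$ and preserves every $\mathcal C_i$. ∎

## 5. Resolution of marked ideals

For germs along $K$, we discard members of $E$ whose zero sets miss $K$, and blow-ups whose centres miss $K_i$.

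**Proposition 5.1.** *To each marked ideal $\mathbf I$ and compact set $K$ one can assign a finite sequence $R(\mathbf I,K)$ of blow-ups of germs along $K$, with the following properties.*

**(R1)** *The sequence is $J$-admissible for every compatible $J$, and its final support misses the preimage of $K$.*

**(R2)** *If $\psi:X^*\to X$ is a local diffeomorphism and $K^*$ is compact with $\psi(K^*)\subset K$, then $R(\psi^*\mathbf I,K^*)$ is the pull-back of $R(\mathbf I,K)$, after discarding blow-ups as above.*

No blow-up is discarded in (R2) when $\psi(K^*)=K$.

*Proof.* We induct on $m$. Steps 1 and 2 construct auxiliary sequences satisfying (R1) and (R2) for special marked ideals of dimension $m\geq1$. Steps 3 and 4 define $R$. The base case $m=0$ is at the start of Step 3.

A sequence given along $K\cap Z$, with centres lying over a closed set $Z$, extends by the identity to a germ along $K$. We may therefore replace $K$ by $K\cap S(\mathbf I)$ whenever convenient.

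**Step 1. The case $D_E^dI=\mathcal O$ near $K\cap S(\mathbf I)$.**

Assume $K\subset S(\mathbf I)$. Since $T$ vanishes on $K$ and $D_ET=\mathcal O$, contact functions exist near each point of $K$.

Suppose first that a contact function $u$ exists along all of $K$. Take the sequence $R(\mathbf I_u,K)$, which exists by induction. Given any compatible $J$, it is admissible for the structure $J^*$ of Lemma 4.1. By that lemma it satisfies (R1) for $\mathbf I$.

This sequence does not depend on $u$. Given $u_0$ and $u_1$, cover $K$ by finitely many compact subsets, each in a neighbourhood to which Lemma 4.2 applies. Let $(X^*,K^*)$ be the disjoint union of these neighbourhoods and subsets. On it, (R2) in dimension $m-1$ and Lemma 4.2 give
$$R(\mathbf I_{u_0},K^*)=\phi^*R(\mathbf I_{u_1},K^*)=R(\mathbf I_{u_1},K^*).$$
As $K^*\to K$ is onto, (R2) gives the same equality along $K$.

In general, choose such a disjoint union $(X^*,K^*)$ that carries a contact function. The two pull-backs of the resulting sequence to $(X^*\times_XX^*,\,K^*\times_KK^*)$ agree, by (R2) and the independence just proved. So its centres descend, one at a time, to germs along $K$ and its preimages. Here we use that compatible germs of ideals along finitely many compact sets glue to a germ along their union.

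Taking fibre products of covers in the same way proves independence of the cover, and (R2). Property (R1) is local.

**Step 2. The case $\operatorname{ord}I\le d$ on $K\cap N$.**

Here $D^dI=\mathcal O$ near $K$. Go through the members of the original list $E$ in order. For each, apply situation (B) to its current strict transform and the current transform $\mathbf I_i$. Perform the sequence given by induction for the resulting marked ideal of dimension $m-1$, along $K_i\cap S(\mathbf I_i)\cap Q$.

By Lemma 4.1, this sequence is $J$-admissible for every compatible $J$. Over $K$, it separates the support from the strict transform of that member. Later blow-ups keep them separate.

At the end, only exceptional divisors created in this step meet $K_i\cap S(\mathbf I_i)$. Lemma 3.2, with $F=\emptyset$ and $j=d$, gives $D_{E_i}^dI_i=\mathcal O$ near that set. Finish by Step 1. Each stage satisfies (R2), and hence so does the whole sequence.

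**Step 3. Reduction to monomials.**

By Lemma 2.1, the set $N_\infty\subset N$ where $I$ has infinite order is open and closed. Blow up the centre equal to $\mathcal N$ near $N_\infty$ and to $\mathcal A$ elsewhere. This removes $N_\infty$ from $N$. If $m=0$, the support is now empty and we are done.

We may thus assume that $I$ has finite order everywhere. There is a unique factorization
$$I=\mathcal M\,G,\qquad\mathcal M=\prod_{\mathcal E\in E}\mathcal E^{a_{\mathcal E}}\mathcal O,$$
in which each $a_{\mathcal E}\ge0$ is locally constant on $Z(\mathcal E)\cap N$, and $G$ does not vanish on any nonempty open subset of any $Z(\mathcal E)\cap N$.

To see this, work near a point $p$. Whenever the ideal vanishes on $Z(\mathcal E)\cap N$ near $p$, Lemma 3.1 lets us divide it by $\mathcal E$. This lowers its order at $p$, so the process stops. Lemma 2.1 on $Z(\mathcal E)\cap N$ then gives the stated property of $G$ near $p$. Uniqueness holds because $a_{\mathcal E}$ is the order of $I$ on a dense open subset of $Z(\mathcal E)\cap N$. Both factors are $J$-ideals for every compatible $J$.

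Assume $\emptyset\neq K\subset S(\mathbf I)$, and let $e=\max_K\operatorname{ord}G$. If $e>0$, form the *companion* marked ideal, with the same $\mathcal N$ and $E$:
$$(G,e)\ \text{ if }e\ge d,\qquad\big(G^{d-e}+\mathcal M^e,\ e(d-e)\big)\ \text{ if }e<d .$$
Its support is $\{\operatorname{ord}G\ge e,\ \operatorname{ord}\mathcal M\ge d-e\}$, and Step 2 applies to it.

Along the resulting sequence put $G_i=(G,e)_i$ and $\mathcal M_{i+1}=\sigma^{e-d}\pi^*\mathcal M_i$. Inductively, $\mathcal M_i$ is a monomial, $I_i=\mathcal M_iG_i$, and the companion's transform is given by the same formula in $G_i$ and $\mathcal M_i$. Since $D^eG=\mathcal O$, Lemma 3.2 gives $\operatorname{ord}G_i\le e$. The companion's support at stage $i$ is therefore
$$S(\mathbf I_i)\cap\{\operatorname{ord}G_i=e\}.$$
So the sequence is $J$-admissible for $\mathbf I$, and at its end $\operatorname{ord}G_i<e$ on $K_i\cap S(\mathbf I_i)$. The non-monomial factor of $I_i$ contains $G_i$, so $e$ has dropped. Repeat until $e=0$ or the support misses $K_i$.

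For (R2), let $e^*\le e$ be the corresponding maximum for $K^*$. If $e^*=e$, the companion pulls back to the companion. Otherwise all blow-ups of this round are discarded over $K^*$.

**Step 4. The case $I=\mathcal M$ near $K$.**

Consider pairs $(p,\Gamma)$, where $p\in K\cap N$ and $\Gamma$ is a set of members of $E$ vanishing at $p$. The *weight* of the pair is $\sum_{\mathcal E\in\Gamma}a_{\mathcal E}(p)$. Among pairs of weight at least $d$, first minimize $k=|\Gamma|$, then maximize the weight $a$, and then take the lexicographically first $\Gamma$. Blow up $\mathcal N+\sum_{\mathcal E\in\Gamma}\mathcal E$ along the open and closed part of its zero set where the weight is $a$. This centre is $J$-admissible for every compatible $J$, and the rule satisfies (R2).

The new divisor has exponent $a-d$. By minimality of $k$, we have $a-d<a_{\mathcal E}(p)$ for every $\mathcal E\in\Gamma$ and every $p\in K$ in the centre. Each point of $N'$ on the new divisor misses the strict transform of some $\mathcal E\in\Gamma$.

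Consider a pair upstairs. If it involves the new divisor, replace that divisor by such an $\mathcal E$. This gives a pair downstairs of the same size and larger weight. Every other pair comes from a pair downstairs of the same size and weight. Finally, $\Gamma$ itself no longer occurs with weight $a$.

Thus $k$ does not decrease. If $k$ is unchanged, $a$ does not increase. If both are unchanged, fewer sets of size $k$ attain the weight $a$. As $k\le m$, the process stops, and the support then misses the preimage of $K$. ∎

## 6. Proofs of Theorems 3 and 1

**Proof of Theorem 3.** Apply Proposition 5.1 to $(X,0,\emptyset,I,1)$ with $K=X$. By (R1) and Lemma 2.3, $J$ lifts to every $X_i$. The centres lie over $Z(I)$, which is nowhere dense by Lemma 2.1, so they have positive codimension. The final transform of $I$ is the unit ideal. Hence the pull-back of $I$ is the product of the pull-backs of the exceptional ideals, which is a monomial in any adapted chart. ∎

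**Proof of Theorem 1.** We first show that the sets in question are zero sets of nonzero $J$-ideals. For a section, the equation $\bar\partial s=0$ says that its components in a local frame generate a $J$-ideal.

For $\Sigma_k$, take local $(1,0)$-coframes $\eta$ on $X$ and $\theta$ on $M$, written as columns, and write $f^*\theta=a\eta$. There are matrices $\tau,\omega$ of $(0,1)$-forms with $(d\eta)^{1,1}=\tau\wedge\eta$ and $(d\theta)^{1,1}=\omega\wedge\theta$. Since $f^*$ preserves types, the $(1,1)$-part of $f^*d\theta=d(a\eta)$ gives
$$\bar\partial a=(f^*\omega)\,a-a\,\tau .$$
So $\bar\partial$ of each minor of $a$ of size $k+1$ is a combination of minors of that size. These minors generate a $J$-ideal, independent of the coframes, whose zero set is $\Sigma_k$.

Now let $I$ be any nonzero $J$-ideal. Let $C_i\subset X_i$ be the zero sets of the centres in Theorem 3, let $\pi_i:X_i\to X$ be the composite maps, and put $Z_i=\pi_i(C_i)$. Off $\bigcup Z_i$, all the blow-ups are trivial and $I$ equals its final transform. Hence $Z(I)=\bigcup Z_i$.

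The map $\pi_i$ is a diffeomorphism over the complement of the compact set $\bigcup_{j<i}Z_j$. So $Z_i\setminus\bigcup_{j<i}Z_j$ is the embedded image of an open subset of the compact almost complex manifold $C_i$. This gives the decomposition into submanifolds of finite volume.

Keep those components of $C_i$ whose images are not contained in $\bigcup_{j<i}Z_j$. There are finitely many, $\pi_i$ is somewhere immersed on each, and their images cover $Z(I)$. So $Z(I)$ is a subvariety.

Finally, suppose $I$ is locally principal, say $I=(g)$ near $x\in Z(I)$. The initial form of $g$ at $x$ is holomorphic. So, in a chart at $x$, the function $g$ has positive winding number on all small circles about $x$ in some complex line. All sufficiently close parallel discs then contain zeros of $g$. Thus every neighbourhood of $x$ in $Z(I)$ has positive $\mathcal H^{2n-2}$-measure. Hence $x$ lies in one of the subvarieties of dimension $n-1$. ∎

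## 7. Images

**Lemma 7.1.** *Let $X$ be compact, possibly with components of different dimensions. Let $f:X\to M$ be pseudoholomorphic of rank at most $r$, where $r\ge1$. Put $A=f(\Sigma_{r-1})$ and $X^\circ=X\setminus f^{-1}(A)$. Then $f|_{X^\circ}=\iota\circ q$, where*

* *$Y$ is an almost complex manifold of dimension $r$;*
* *$q:X^\circ\to Y$ is a proper surjective pseudoholomorphic submersion;*
* *$\iota:Y\to M\setminus A$ is a proper pseudoholomorphic immersion of finite volume.*

*The points with more than one $\iota$-preimage form a closed subset of $M\setminus A$ of $\sigma$-finite $\mathcal H^{2r-2}$-measure.*

*Proof.* On $X^\circ$ the rank is constant. So a small neighbourhood of $x\in X^\circ$ maps submersively onto an almost complex submanifold $\Lambda$ of dimension $r$. Let $q(x)$ be the germ of $\Lambda$ at $f(x)$. Let $Y$ be the set of these germs, with the submanifolds $\Lambda$ as charts, and let $\iota$ send a germ to its base point.

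By the remark after Lemma 2.1, two distinct germs at one point have representatives whose intersection has $\sigma$-finite $\mathcal H^{2r-2}$-measure. The corresponding charts are disjoint in $Y$, so $Y$ is Hausdorff. It is second countable because $q$ is continuous, open and onto. Both $q$ and $\iota$ are proper because $f:X^\circ\to M\setminus A$ is.

The multiple points of a proper immersion form a closed set. Locally this set lies in the pairwise intersections of finitely many distinct sheets, which gives the measure bound.

It remains to bound the volume. Let $\mathrm{II}$ be the second fundamental form of an almost complex submanifold of $X$. From
$$\mathrm{II}(v,Jw)=J\,\mathrm{II}(v,w)+((\nabla_vJ)w)^\perp$$
and symmetry, we get $|\mathrm{II}(v,v)+\mathrm{II}(Jv,Jv)|\le C|v|^2$ with $C$ depending only on $X$. After an isometric embedding of $X$ in Euclidean space, all such submanifolds therefore have uniformly bounded mean curvature $H$.

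For a compact submanifold of real dimension $s\ge2$, the Michael–Simon inequality [MS] gives $\operatorname{vol}^{(s-1)/s}\le c\int|H|$. Hence all compact almost complex submanifolds of $X$ have volume at least some $\delta>0$, where a point has volume $1$. This applies to the fibres of $q$. The coarea formula on each component of $X$ now gives
$$\delta\operatorname{vol}(Y)\le\int_X|df|^{2r}<\infty.\qquad∎$$

**Proof of Theorem 2.** We use the standard fact that a closed $\mathcal H^{s-1}$-null subset of a connected real $s$-manifold has dense connected complement.

(a) We prove this for possibly disconnected $X$ and maps of rank at most $r$, by induction on $r$. For $r=0$ the image is finite.

For $r\ge1$, apply Theorem 1 to each component of $X$ not contained in $\Sigma_{r-1}$. Together with the remaining components, this gives a compact almost complex manifold $X_*$ and a pseudoholomorphic map $h:X_*\to X$ with image $\Sigma_{r-1}$. The map $f\circ h$ has rank at most $r-1$ and image $A$. Induction gives the filtration of $A_{r-1}=A$, with $\mathcal H^{2r-2}(A)<\infty$. Lemma 7.1 supplies $Y_r=Y$, and gives $\mathcal H^{2r}(f(X))<\infty$.

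Consider a component of $X$, of dimension $n$, on which the rank $r$ is attained. In it, $\Sigma_{r-1}$ is $\mathcal H^{2n-1}$-null. Off $\Sigma_{r-1}$, the set $f^{-1}(A)$ is locally the product of a subset of $A$ with an open subset of $\mathbb R^{2n-2r}$. So $f^{-1}(A)$ is $\mathcal H^{2n-1}$-null, and $X^\circ$ meets this component in a dense connected set. Hence $Y$ has finitely many components.

(b) Now $X$ is connected, so $Y$ is connected and $\iota(Y)$ is dense in $f(X)$. Let $B$ be the union of $A$ and the multiple points of $\iota$. It is compact and has $\sigma$-finite $\mathcal H^{2r-2}$-measure. The set $Y\setminus\iota^{-1}(B)$ is connected and dense in $Y$, and $\iota$ embeds it properly in $M\setminus B$, with image $f(X)\setminus B$.

Integration over this submanifold is a rectifiable current of finite mass. Its boundary is a flat chain of real dimension $2r-1$ supported in $B$. A flat $k$-chain with $\mathcal H^k$-null support vanishes [F, 4.1.20], so the current is closed.

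(c) If $r=\dim X$, this is the definition. If $r=\dim M$, we may assume $M$ connected. Then $\iota$ is a proper local diffeomorphism into the connected dense set $M\setminus A$, so $f(X)=M$.

Let $r=1$. Then $A$ is finite and $Y$ is a connected Riemann surface. We show that $Y$ is a compact Riemann surface minus finitely many points.

Let $p\in A$ and $x\in f^{-1}(p)$. By Lemma 2.1 applied to the preimage of $\{p\}$, the map $f$ has a nonzero holomorphic initial form $P$ at $x$, in a chart at $p$. There is a pseudoholomorphic disc through $x$ in any tangent direction [NW]. Choose a direction on which $P\ne0$. After rescaling, we obtain a disc $u:\{|\zeta|<2\}\to X$ with $u(0)=x$ and $(f\circ u)^{-1}(A)=\{0\}$. Then $\gamma_x=q\circ u$ is a nonconstant holomorphic map from the punctured disc to $Y$.

Choose an open neighbourhood $\Omega$ of $p$ that misses $A\setminus\{p\}$ and $f(u(\{|\zeta|=1\}))$. The restriction
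$$\gamma_x:\{0<|\zeta|<1,\ f(u(\zeta))\in\Omega\}\longrightarrow\iota^{-1}(\Omega)$$
is proper and open, so its image is a union of components. Let $U_x\subset f^{-1}(\Omega)$ be a connected open neighbourhood of $x$. The set $U_x\cap X^\circ$ is connected, and contains $u(\zeta)$ for small $\zeta\ne0$. Hence
$$q(U_x\cap X^\circ)\subset\gamma_x(\{0<|\zeta|<1\}).$$
Finitely many $U_x$ cover $f^{-1}(A)$. So $Y$ is the union of a compact set and finitely many sets $\gamma_x(\{0<|\zeta|<1\})$.

If $Y$ is uniformized by the disc, the Schwarz–Pick lemma shows that each of these sets has finite hyperbolic area. Then $Y$ has finite hyperbolic area, so it is a compact Riemann surface $\bar Y$ minus finitely many points. Otherwise $Y$ is $\mathbb{CP}^1$, a torus, $\mathbb C$ or $\mathbb C^*$, and the same conclusion holds.

At each puncture, the cluster set of $\iota$ is nonempty and connected. By properness it lies in the finite set $A$. So $\iota$ extends continuously to $\bar Y$. A continuous map from a Riemann surface that is pseudoholomorphic off a finite set is pseudoholomorphic [GR]. The extension $\bar Y\to M$ is somewhere immersed and has image $f(X)$. ∎
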